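\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{convention}[thm]{Convention}
\newtheorem{remark}[thm]{Remark}

\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\f}{\varphi}
\newcommand{\eps}{\varepsilon}

\title{On the unirationality of quadric bundles of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
A variety over a field $K$ is called unirational when its function field
embeds in a purely transcendental extension of $K$. A smooth projective
unirational variety is geometrically rationally connected and has a
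$K$-point. Whether these two conditions suffice is an old question, recorded
as Probl\`eme~5.1 in \cite{CT}. Quadric bundles over the line are among the
simplest test cases. They become rational over $\overline K$, so that the
whole difficulty lies in making use of the given point. Quadric bundles over
$\P^n$, whose unirationality is a problem already over $\C$, can be seen as
quadric bundles over a line defined over a function field.

This paper gives a positive answer for quadric bundles whose rank exceeds a
linear function of the degree of the coefficients. The bound depends neither
on the field nor on the dimension of the base, and the bundle need not be
general. The terminology is fixed in Definition~\ref{def:qb}.

\begin{thm}\label{thm:main}
Let $K$ be a field of characteristic different from $2$, and let
$\pi:X\to\P^n$ be a quadric bundle over $K$ of degree at most $e$, where
$e\geq 1$. Let $D\subset\P^n$ be the locus of fibers of rank less than $28e$.
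Assume that $D$ is empty or has codimension at least $2$, and that the smooth
locus of $X$ has a $K$-point outside $\pi^{-1}(D)$. Then $X$ is unirational
over $K$.
\end{thm}

The earlier results are of two kinds. Those of the first kind restrict the
field. If $K$ is $C_r$ and the rank is larger than $2^{r+n}$, then $\pi$ has
a rational section by the Tsen--Lang theorem, \cite{La}. Over a local field,
Koll\'ar showed that a smooth quadric bundle over $\P^1$ with a point is
unirational, \cite[Corollary 1.8]{Ko}. Those of the second kind restrict the
degree $\delta$ of the discriminant. An $m$-dimensional quadric bundle over
$\P^1$ has anticanonical volume $(m-1)^{m-1}(4m-\delta)$. Koll\'ar and Mella
proved that conic bundles with positive volume and a point are unirational,
\cite{KM}. In the work closest to the present one, Massarenti \cite{Ma}
treated higher dimensions in the same range $\delta<4m$, under further
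hypotheses. For instance he proved unirationality for a general bundle over
a number field with $\delta$ odd, and for a general bundle with a point when
$m\leq 5$. For divisors of bidegree $(e,2)$ in $\P^1\times\P^m$ one has
$\delta=e(m+1)$, so this range ends at $e=3$. Theorem~\ref{thm:main} reaches
every $e$, and it allows $\delta$ to be as large as about $m^2/28$.

\begin{cor}\label{cor:main}
Let $\operatorname{char}K\neq 2$, $e\geq 1$ and $m\geq 28e$. Then $X$ is
unirational over $K$ in each of the following cases:
\begin{itemize}
\item[i)] $X\subset\P^1\times\P^m$ is a smooth divisor of bidegree $(e,2)$
and $X(K)\neq\emptyset$;
\item[ii)] $X\subset\P^n\times\P^m$ is a smooth divisor of bidegree $(e,2)$
and $K$ is algebraically closed;
\item[iii)] $X\subset\A^{m+n}$ has a smooth $K$-point and is given by
$$q_0(x_1,\ldots,x_m)=a(t_1,\ldots,t_n),$$
where $q_0$ is a nondegenerate quadratic form, $a$ is a nonzero polynomial
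of degree at most $e$, and $e$ is even.
\end{itemize}
\end{cor}

In case ii) the Tsen--Lang theorem asks for $m\geq 2^n$. One may also compare
the linear bound with the doubly exponential one obtained in \cite{Ch} for
general hypersurfaces in projective space.

Theorem~\ref{thm:main} applies to varieties that are not rational. Schreieder
proved the stable irrationality of very general hypersurfaces of logarithmic
degree with a multiple linear subspace, \cite{Sc}. In large dimension, those
of multiplicity $d-2$ turn out to be unirational.

\begin{cor}\label{cor:main2}
Let $n\geq 2$, $r$ and $d$ be integers with
$$2^{n-1}-2\leq r\leq 2^n-2\qquad\text{and}\qquad n+2\leq d\leq\frac{r+1}{28}.$$
Then a very general complex hypersurface of degree $d$ in $\P^{n+r+1}$ with
multiplicity $d-2$ along an $r$-plane is unirational and not stably rational.
Such integers exist in every dimension $n+r\geq 316$.
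\end{cor}

The constant $28$ has not been optimized, and the method says nothing about
bundles of small rank. For conic bundles of large degree the answer is
expected to be negative, see \cite{DJR}.

Here is an outline of the argument over $\P^1$. The value of the quadratic
form $q$ on a vector $x$ of polynomials is a binary form. I look for a
rational family of vectors on which $q(x)$ is a fixed form $g$ times a moving
linear factor. The root of this factor gives a rational multisection, and
Enriques' criterion concludes. The condition on $x$ is a system of about $4e$
quadratic equations, which must be solved without extracting roots. I restrict
it to a translate of the span of pairwise orthogonal vectors $z_1,z_2,\ldots$
The values $q(z_i)$ cannot be prescribed over an arbitrary field, so I take
them as a basis of the space in which the equations are written. The linear
terms can be prescribed, and a suitable choice makes the system triangular.
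The rational point is used for the last equation. The bound is linear because
each orthogonality condition is a single linear equation over $K(\P^1)$.

Several ingredients have precedents. Vectors of polynomials are the tool of
\cite{La}. For constant vectors, the passage to an intersection of quadrics is
\cite[Proposition 3.1]{Ma}, which rests on \cite{Ot}. The successive choice of
orthogonal vectors goes back to Brauer, \cite{Br}. Triangular forms of
underdetermined quadratic systems appear in \cite{MHT}, where they are solved
by square roots.

Section~\ref{sec:not} sets up the notation. Section~\ref{sec:red} derives
unirationality from the existence of a suitable chain of orthogonal vectors.
Section~\ref{sec:orth} turns the hypothesis on the rank into a supply of
orthogonal vectors. In Section~\ref{sec:proof} the chain is constructed, and
the theorem and its corollaries are proved.

\section{Notation and conventions}\label{sec:not}
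Throughout, $K$ is a field of characteristic different from $2$. Projective
bundles parametrize lines.

\begin{definition}\label{def:qb}
Let $E=\bigoplus_{i=1}^N\O(a_i)$ be a split vector bundle on $\P^n$, with
$n\geq1$, and let $q:E\to\O(l)$ be a generically nondegenerate quadratic form.
In coordinates
$$q=\sum_{i\leq j}q_{ij}x_ix_j,$$
where $q_{ij}$ is a form of degree $l-a_i-a_j$ on $\P^n$. The associated
\emph{quadric bundle} is the divisor $X=\{q=0\}\subset\P(E)$ with its
projection $\pi:X\to\P^n$.
\begin{itemize}
\item[-] $X$ has \emph{degree at most $e$} if $l-2a_i\leq e$ for all $i$,
that is, if all the degrees $l-a_i-a_j$ are at most $e$;
\item[-] the \emph{rank} of a fiber is the rank of $q$ at the corresponding
point of $\P^n$.
\end{itemize}
\end{definition}

Over $\P^1$ every vector bundle splits, so the splitting is no restriction
there. A divisor of bidegree $(e,2)$ corresponds to $E$ trivial and $l=e$. If
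the rank is at least $3$ outside a subset of codimension $2$, then $X$ is
geometrically integral. Replacing $(E,l)$ with $(E(k),l+2k)$ changes neither
$X$ nor its degree.

The following standard fact shows that the hypothesis on $D$ is mild.

\begin{lem}\label{lem:smooth}
Let $q:E\to\O(l)$ be a quadratic form on $\P^n$ whose zero scheme
$X\subset\P(E)$ is a smooth divisor. Then $q$ is generically nondegenerate,
and it has corank at most $1$ outside a closed subset of codimension at
least $2$.
\end{lem}
\begin{proof}
I may assume $K=\overline K$. Suppose that $q$ has corank at least $c+1$ along
an irreducible subvariety $Y\subseteq\P^n$ of codimension $c\in\{0,1\}$. Near
a general point $u\in Y$, the variety $Y$ is smooth and the kernels of $q$
form a vector bundle on $Y$. Trivialize $E$ and $\O(l)$ near $u$. If $v$ is a
local section of the kernel bundle, differentiating $q(v)=0$ shows that the
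derivatives of $q$ in the directions tangent to $Y$ vanish at $v(u)$. When
$c=1$, the derivative in a transversal direction is a quadratic form on
$\ker q_u$, and it has a nontrivial zero since $\dim\ker q_u\geq2$. In both
cases some point of $\P(\ker q_u)$ is singular on $X$, a contradiction.
\end{proof}

\begin{convention}\label{con:line}
When the base is $\P^1$, with coordinates $s,t$, I write:
\begin{itemize}
\item[-] $o=[1:0]$, and $h(o)=h(1,0)$ for a binary form $h$;
\item[-] $R_k$ for the space of binary forms of degree $k$ over $K$;
\item[-] $V=H^0(\P^1,E)$, so that $q$ induces a quadratic map $q:V\to R_l$;
\item[-] $B(z,w)=q(z+w)-q(z)-q(w)$, so that $B(z,z)=2q(z)$;
\item[-] $\Sigma^\perp=\{w\in V: B(z,w)=0\text{ for all }z\in\Sigma\}$, for a
subset $\Sigma\subset V$.
\end{itemize}
Two sections $z,w\in V$ are \emph{orthogonal} if $B(z,w)=0$ in $R_l$.
\end{convention}

\section{From unirationality to a triangular system}\label{sec:red}
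In this section $\pi:X\to\P^1$ is a quadric bundle whose fibers have rank at
least $3$, and $l\geq 2$. I begin with the version of Enriques' criterion that
will be used.

\begin{lem}\label{lem:enriques}
Let $\tau$ be an indeterminate. Assume that there are $x\in V\otimes K[\tau]$,
a nonzero $g\in R_{l-1}$, and nonzero polynomials $A,C\in K[\tau]$ of
different degrees, such that
$$q(x)=g\cdot(As+Ct).$$
Then $X$ is unirational.
\end{lem}
\begin{proof}
Work on the chart $s=1$, where $x$ is a vector with entries in $K[\tau,t]$.
The function $\f=-A/C\in K(\tau)$ is not constant, hence $g(1,\f)\neq0$.
Therefore $t=\f$ is a simple root of $q(x)\in K(\tau)[t]$. Let
$\xi\in K(\tau)^N$ be the value of $x$ at $t=\f$. If $\xi$ were zero, then
$(t-\f)^2$ would divide $q(x)$. So $\xi$ is a nonzero isotropic vector for the
form obtained from $q$ by the substitution $t=\f$.

Thus the generic fiber of $\pi$, a smooth quadric over $K(t)$, acquires a
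point over the extension $K(t)\to K(\tau)$, $t\mapsto\f$. Projecting from this
point, it becomes rational over $K(\tau)$. Its function field is then purely
transcendental over $K$ and contains $K(X)$.
\end{proof}

The vector $x$ will be produced from the following data.

\begin{definition}\label{def:chain}
A \emph{chain} for $q$ consists of pairwise orthogonal sections
$z_1,\ldots,z_l\in V$ and one more section $y\in V$, such that:
\begin{itemize}
\item[a)] $q(z_1)=tg$ for some $g\in R_{l-1}$;
\item[b)] the forms $sg,\ tg,\ q(z_2),\ldots,q(z_l)$ are a basis of $R_l$;
\item[c)] $B(z_1,y)=\beta sg-q(z_2)$ for some $\beta\in K^*$;
\item[d)] $B(z_i,y)\equiv-q(z_{i+1})$ modulo $W_{i-1}$, for $2\leq i\leq l-1$.
\end{itemize}
Here and below $W_1=\langle sg,tg\rangle$ and
$W_i=\langle sg,tg,q(z_2),\ldots,q(z_i)\rangle\subseteq R_l$.
\end{definition}

Note that nothing is required of $q(y)$, and that the only condition on the
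values $q(z_2),\ldots,q(z_l)$ themselves is linear independence.

\begin{pro}\label{pro:reduction}
If $q$ admits a chain, then $X$ is unirational.
\end{pro}
\begin{proof}
Let $u_1,\ldots,u_l$ be unknown scalars and put $x=y+\sum_iu_iz_i$. By
orthogonality
$$q(x)=q(y)+\sum_{i=1}^lu_i^2\,q(z_i)+\sum_{i=1}^lu_i\,B(z_i,y).$$
I expand this in the basis b). Fix $i$ with $1\leq i\leq l-1$. By c) and d),
the coefficient of $q(z_{i+1})$ in $B(z_k,y)$ is $0$ for $k<i$, and it is $-1$
for $k=i$. By a) and c), the unknown $u_1$ contributes $u_1^2$ to the
coefficient of $tg$ and $\beta u_1$ to that of $sg$. Hence
\begin{equation}\label{eq:expansion}
q(x)=(\beta u_1+\mu)\,sg+(u_1^2+\nu)\,tg
+\sum_{i=1}^{l-1}\bigl(u_{i+1}^2-u_i+\lambda_i\bigr)\,q(z_{i+1}),
\end{equation}
where $\mu,\nu\in K[u_2,\ldots,u_l]$ and $\lambda_i\in K[u_{i+1},\ldots,u_l]$
have degree at most $1$.

Now set $u_l=\tau$, and define by descending recursion
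$$u_i=u_{i+1}^2+\lambda_i(u_{i+1},\ldots,u_l),\qquad i=l-1,\ldots,1.$$
Then $u_i\in K[\tau]$ is monic of degree $2^{l-i}$, and the last sum in
\eqref{eq:expansion} vanishes. What remains is $q(x)=g\cdot(As+Ct)$, with
$A=\beta u_1+\mu$ and $C=u_1^2+\nu$. As polynomials in $\tau$, both $\mu$ and
$\nu$ have degree at most $2^{l-2}$. Since $\beta\neq0$, it follows that
$\deg A=2^{l-1}$ and $\deg C=2^l$. So Lemma~\ref{lem:enriques} applies.
\end{proof}

To build a chain I need to know that $q$ still takes many values after a large
number of orthogonality conditions have been imposed.

\section{From large rank to orthogonal sections}\label{sec:orth}
In this section $\pi:X\to\P^1$ is a quadric bundle of degree at most $e$, with
$e\geq1$, and all its fibers have rank at least $28e$. I also assume
$$l\geq 4e-3.$$

\begin{pro}\label{pro:span}
Let $\Sigma\subset V$ be any set of at most $4e$ sections. Then the values
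$q(w)$, for $w\in\Sigma^\perp$, span $R_l$.
\end{pro}
\begin{proof}
Let $S\subseteq R_l$ be the span of these values. It contains $B(w,w')$ for
all $w,w'\in\Sigma^\perp$.

Let $F$ be the kernel of the map $E\to\O(l)^{\oplus\Sigma}$ with components
$B(z,\cdot)$, $z\in\Sigma$. Then $\Sigma^\perp=H^0(F)$. The quotient $E/F$
embeds in $\O(l)^{\oplus 4e}$, so it is locally free, and $F$ is a subbundle
of corank at most $4e$. Write $F=\bigoplus_i\O(b_i)$, and let
$\beta_{ik}\in R_{l-b_i-b_k}$ be the entries of the matrix of $B$ on $F$. Put
$$f=\Bigl\lceil\frac{l-e}{2}\Bigr\rceil,\qquad \eps_i=\max\{0,f-b_i\}.$$

I first bound the $\eps_i$. The hypothesis on the degree gives $a_i\geq f$ for
all $i$, that is, $H^1(E(-f-1))=0$. Therefore
\begin{equation}\label{eq:eps}
\sum_i\eps_i=h^1(F(-f-1))\leq h^0\bigl((E/F)(-f-1)\bigr)
\leq 4e(l-f)\leq 2e(l+e).
\end{equation}

Call a pair of indices $(i,k)$ \emph{good} if $\eps_i+\eps_k\leq(l+e)/5$. I
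claim that the forms $\beta_{ik}$, with $(i,k)$ good, have no common zero in
$\P^1(\overline K)$. Restricting a symmetric bilinear form to a subspace of
codimension $c$ lowers the rank by at most $2c$. So at any
$u\in\P^1(\overline K)$ the matrix $(\beta_{ik}(u))$ has rank at least
$28e-8e=20e$. Choose a nonzero minor of order $20e$, and a nonzero term in its
expansion. This gives $20e$ pairs $(i,k)$ with $\beta_{ik}(u)\neq0$, no two of
them in the same row or in the same column. By \eqref{eq:eps}, the sum of
$\eps_i+\eps_k$ over these pairs is at most $4e(l+e)$. Hence one of them is
good, and the claim follows.

Let $(i,k)$ be a good pair. From $l\geq4e-3$ and $e\geq1$ I get
$$b_i\geq f-\eps_i\geq\frac{l-e}{2}-\frac{l+e}{5}=\frac{3l-7e}{10}
\geq\frac{5e-9}{10}>-1.$$
So $b_i\geq0$, and likewise $b_k\geq0$. Pairing the sections of $\O(b_i)$ with
those of $\O(b_k)$ then shows that
\begin{equation}\label{eq:ideal}
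\beta_{ik}\,R_{b_i+b_k}\subseteq S.
\end{equation}
Moreover
$$l-b_i-b_k\leq l-2f+\eps_i+\eps_k\leq e+\frac{l+e}{5}<\frac{l+2}{2},$$
where the last inequality is equivalent to $3l>12e-10$. Thus $\beta_{ik}$ has
degree at most $d:=\lfloor(l+1)/2\rfloor$.

Let $J\subseteq K[s,t]$ be the ideal generated by the $\beta_{ik}$ with
$(i,k)$ good. By \eqref{eq:ideal} I have $J_l\subseteq S$. The generators have
degree at most $d$ and no common zero, so $J_d\otimes\overline K$ contains two
coprime forms. Two coprime binary forms of degree $d$ generate all forms of
degree at least $2d-1$. As $l\geq2d-1$, this gives $J_l=R_l$, and so $S=R_l$.
\end{proof}

\begin{lem}\label{lem:orth}
Let $\Sigma\subset V$ be a set of at most $m$ sections, and let $W\subset R_l$
be a subspace of codimension $h\geq1$, with $m+h\leq4e+1$. Then there are
pairwise orthogonal sections $w_1,\ldots,w_h\in\Sigma^\perp$ such that
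$q(w_1),\ldots,q(w_h)$ give a basis of $R_l/W$.
\end{lem}
\begin{proof}
Suppose that $w_1,\ldots,w_{j-1}$ have been chosen, with $j\leq h$. The set
$\Sigma\cup\{w_1,\ldots,w_{j-1}\}$ has at most $4e$ elements. By
Proposition~\ref{pro:span} there is a section $w_j$ orthogonal to this set,
whose value lies outside the proper subspace
$W+\langle q(w_1),\ldots,q(w_{j-1})\rangle$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
The next lemma and proposition take place in the following setting.

\begin{convention}\label{con:proof}
The field $K$ is infinite, $\pi:X\to\P^1$ is a quadric bundle of degree at
most $e$, with $e\geq 1$, all fibers have rank at least $28e$, and $p$ is a
$K$-point of the smooth locus of $X$. I choose the coordinates so that
$\pi(p)=o$, and I twist $E$ so that
$$l\in\{4e,\,4e+1\}.$$
Then $a_i\geq(l-e)/2\geq3/2$, hence $a_i\geq2$, for all $i$. The results of
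Section~\ref{sec:orth} apply both to $(E,l)$ and to $(E(-1),l-2)$.
\end{convention}

The point $p$ provides the first member of the chain. This is the only place
where it is used.

\begin{lem}\label{lem:first}
There are $z_1\in V$ and $g\in R_{l-1}$ such that
$$q(z_1)=tg,\qquad g(o)\neq0,\qquad B(z_1,V)\supseteq tR_{l-1}.$$
\end{lem}
\begin{proof}
On the chart $s=1$ write $q=q^{(0)}+tq^{(1)}+\cdots$, where the $q^{(j)}$ are
quadratic forms on $K^N$, and let $B^{(0)}$ be the polar form of $q^{(0)}$.
Let $v_0\in K^N$ represent $p$. For $v_1\in K^N$ I have
$$q(v_0+tv_1)\equiv t\bigl(q^{(1)}(v_0)+B^{(0)}(v_0,v_1)\bigr)\pmod{t^2}.$$
Since $X$ is smooth at $p$, the scalar $q^{(1)}(v_0)$ and the linear form
$B^{(0)}(v_0,\cdot)$ are not both zero. So $v_1$ can be chosen to make the
coefficient of $t$ nonzero. All summands of $E(-1)$ have positive degree,
hence $v_0+tv_1$ defines a section $v\in H^0(E(-1))$. Its value
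$q(v)\in R_{l-2}$ has a simple zero at $o$.

Apply Lemma~\ref{lem:orth} to $(E(-1),l-2)$, with $\Sigma=\{v\}$ and $W=0$.
Here $m=1$ and $h=l-1$, so $m+h=l\leq4e+1$. I obtain pairwise orthogonal
sections $w_1,\ldots,w_{l-1}$ of $E(-1)$, orthogonal to $v$, whose values are
a basis of $R_{l-2}$. Define
$$z_1=sv+t(w_1+\cdots+w_{l-1})\in V.$$
Then $q(z_1)=s^2q(v)+t^2\sum_jq(w_j)$ has a simple zero at $o$. That is,
$q(z_1)=tg$ with $g(o)\neq0$. The forms $B(z_1,tw_j)=2t^2q(w_j)$ span
$t^2R_{l-2}$. Together with $B(z_1,z_1)=2tg$ they span $tR_{l-1}$.
\end{proof}

\begin{pro}\label{pro:chain}
In the setting of Convention~\ref{con:proof}, the form $q$ admits a chain.
\end{pro}
\begin{proof}
Take $z_1$ and $g$ from Lemma~\ref{lem:first}, and write
$Z_i=\{z_1,\ldots,z_i\}^\perp$. For $i=1,\ldots,l-1$ I choose inductively
$z_{i+1}\in Z_i$ such that
\begin{itemize}
\item[1)] $q(z_{i+1})\notin W_i$,
\item[2)] $B(z_{i+1},Z_i)+W_i=R_l$,
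\item[3)] $q(z_{i+1})(o)\neq0$.
\end{itemize}
Assume that $z_1,\ldots,z_i$ have been found. By 1) at the previous steps,
$W_i$ has dimension $i+1$, hence codimension $h=l-i$ in $R_l$. Since
$i+h=l\leq4e+1$, Lemma~\ref{lem:orth} gives pairwise orthogonal
$w_1,\ldots,w_h\in Z_i$ whose values are a basis of $R_l/W_i$. Their sum $w$
satisfies
$$q(w)=\sum_jq(w_j)\notin W_i,\qquad B(w,w_j)=2q(w_j).$$
So $w$ fulfills 1) and 2). By Proposition~\ref{pro:span}, some element of
$Z_i$ fulfills 3). Each of the three conditions is Zariski open on the vector
space $Z_i$, and $K$ is infinite. Hence some $z_{i+1}\in Z_i$ fulfills all of
them.

The sections $z_1,\ldots,z_l$ are pairwise orthogonal and satisfy a) and b) of
Definition~\ref{def:chain}. It remains to find $y$. Put
$$\beta=\frac{q(z_2)(o)}{g(o)},$$
which is nonzero by 3). The form $\beta sg-q(z_2)$ vanishes at $o$, so it lies
in $tR_{l-1}$. By Lemma~\ref{lem:first} there is $y_1\in V$ with
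$B(z_1,y_1)=\beta sg-q(z_2)$.

Let $2\leq i\leq l-1$, and suppose that $y_{i-1}$ has been defined. Condition
2) for $z_i$ reads $B(z_i,Z_{i-1})+W_{i-1}=R_l$. So there is
$y_i\in y_{i-1}+Z_{i-1}$ with
$$B(z_i,y_i)\equiv-q(z_{i+1})\pmod{W_{i-1}}.$$
For $k<i$ I have $B(z_k,y_i)=B(z_k,y_{i-1})$, so the conditions obtained
earlier are preserved. Therefore $y=y_{l-1}$ satisfies c) and d).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $p$ be the given point. Suppose first that $n=1$, so that $D$ is empty. If
$K$ is infinite, the theorem follows from Propositions~\ref{pro:chain}
and~\ref{pro:reduction}. If $K$ is finite, then $K(t)$ is a $C_2$ field,
\cite{La}, and every quadratic form in at least $5$ variables over it is
isotropic. In this case $X$ is even rational.

Let now $n\geq2$. The lines through $\pi(p)$ are parametrized by $\P^{n-1}$.
Let $\ell$ be the generic one, defined over $K'=K(\P^{n-1})$. The closed set
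$D$ does not contain $\pi(p)$ and has dimension at most $n-2$, so $\ell$ does
not meet it. The restriction $X_\ell\to\ell$ is therefore a quadric bundle
over $\P^1_{K'}$, of degree at most $e$, and all its fibers have rank at least
$28e$.

The point $p$ is a smooth $K'$-point of $X_\ell$. Indeed, the differential of
$q$ at $p$ is a nonzero linear form on $T_p\P(E)$, defined over $K$. If it
vanishes on the vertical directions, then it comes from a nonzero linear form
on $T_{\pi(p)}\P^n$, and such a form does not vanish on the generic direction.

By the case $n=1$, the function field of $X_\ell$ embeds in a purely
transcendental extension of $K'$. This function field is $K(X)$, and $K'$ is
purely transcendental over $K$. Hence $X$ is unirational over $K$.
\end{proof}

\begin{remark}
The function $\f=-A/C$ has degree at most $2^l$. So the parametrization of $X$
obtained in this way has degree at most $2^{4e+1}$, whatever the dimensions of
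the base and of the fibers.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In cases i) and ii), Lemma~\ref{lem:smooth} shows that the first projection is
a quadric bundle of degree at most $e$, with fibers of rank at least
$m\geq28e$ outside codimension $2$. In i) the locus $D$ is empty, and any
$K$-point will do. In ii) a general point will do.

In case iii), let $\tilde a(t_0,\ldots,t_n)$ be the homogenization of $a$ in
degree $e$. Take $l=0$, $E=\O(-e/2)\oplus\O^{\oplus m}$, and
$$q=q_0(x_1,\ldots,x_m)-\tilde a\,x_0^2.$$
This is a quadric bundle over $\P^n$ of degree at most $e$, and all its fibers
have rank at least $m$. It contains $X$ as the open subset $t_0x_0\neq0$.
Theorem~\ref{thm:main} applies in the three cases.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main2}]
Choose coordinates $t_0,\ldots,t_n,x_0,\ldots,x_r$ in which the $r$-plane is
$\{t_0=\cdots=t_n=0\}$. The equation of the hypersurface is
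$$\sum_{i\leq j}a_{ij}(t)x_ix_j+\sum_ib_i(t)x_i+c(t)=0,$$
where $a_{ij}$, $b_i$ and $c$ are forms of degrees $d-2$, $d-1$ and $d$. So
the hypersurface is birational to the quadric bundle $X\to\P^n$ with $l=d$,
$E=\O(1)^{\oplus(r+1)}\oplus\O$, and
$$q=\sum_{i\leq j}a_{ij}x_ix_j+\sum_ib_ix_iw+cw^2.$$
These divisors move in a base point free linear system on $\P(E)$, hence a
general one is smooth. It has degree at most $d$, and by
Lemma~\ref{lem:smooth} its fibers have rank at least $r+1\geq28d$ outside
codimension $2$. It is unirational by Theorem~\ref{thm:main}.

For the second assertion I use \cite[Theorem 8.1]{Sc}: if $n+r\geq3$,
$2^{n-1}-2\leq r\leq2^n-2$ and $d\geq n+2$, then a very general complex
hypersurface of degree $d$ in $\P^{n+r+1}$ with multiplicity $d-2$ along an
$r$-plane has no integral decomposition of the diagonal. Such a hypersurface
is not stably rational, \cite[Lemma 2.4]{Sc}.

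Finally take $d=n+2$. For $n=9$ the numerical conditions hold when
$307\leq r\leq510$, and this covers the dimensions from $316$ to $519$. For
$n\geq10$ one has $2^{n-1}-1\geq28(n+2)$, so every $r$ between $2^{n-1}-2$ and
$2^n-2$ is allowed. This covers all dimensions from $520$ on.
\end{proof}

\end{document}
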